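\documentclass[12pt,oneside,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=2.5cm,bottom=3cm,left=3cm,right=2.5cm]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{defi}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title[Sparsity of congruences and of large Brauer groups]{Sparsity of congruent elliptic curves and of K3 surfaces with large Brauer group}
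\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Frey--Mazur conjecture, and V\'arilly-Alvarado's conjecture on Brauer groups in any family of K3 surfaces, hold outside $O(B^{\varepsilon})$ geometric isomorphism classes of height at most $B$, with bounds that depend on $\varepsilon$. Both results are uniform over number fields of bounded degree. The proofs use a determinant method on covers of growing degree, together with monodromy arguments.
\end{abstract}

\maketitle

\tableofcontents

\section{\textbf{Introduction}}

Let $E$ and $E'$ be elliptic curves over a number field $K$. They are called congruent modulo $n$ if $E[n]$ and $E'[n]$ are isomorphic as modules for the absolute Galois group $G_K$. The Frey--Mazur conjecture, which goes back to \cite{Mazur}, predicts in its uniform form that congruent curves are isogenous once $n$ is large in terms of $[K:\Q]$.

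Fix an integer $d\geq 1$. We call a pair $(j,j')\in\Qb^2$ \emph{$n$-exceptional} if $j$ and $j'$ are the invariants of two elliptic curves over a number field $K$ of degree at most $d$ which are congruent modulo $n$ but not isogenous over $K$. With $H$ the absolute Weil height, we study the counting function
$$N(M,B):=\sharp\{(j,j') : H(j),H(j')\leq B,\ (j,j')\text{ is $n$-exceptional for some }n>M\}.$$
Our first result shows that its growth exponent tends to zero with $1/M$.

\begin{thm}\label{FM}
For every $\varepsilon>0$ there is an integer $M=M(d,\varepsilon)$ such that
$$N(M,B)\ll_{d,\varepsilon} B^{\varepsilon}.$$
\end{thm}

The conjecture says that $N(M,B)=0$ for large $M$. Over $\Q$ there are congruences modulo $17$ between non-isogenous curves \cite{Billerey}, and none modulo a larger prime up to conductor $500\,000$ \cite{CF}. Bakker and Tsimerman \cite{BT} proved the analogue for complex function fields. Over number fields, Masser and W\"ustholz \cite{MW} bound $n$ by a power of the logarithmic height. The sieve arguments of Jones \cite{Jones} and Zywina \cite{Zywina} exclude congruences of large modulus for almost all pairs over a fixed field, but they leave exceptional sets of polynomial size. We know of no earlier bound for $N(M,B)$ with arbitrarily small exponent, even for $d=1$, where there are $\asymp B^4$ pairs in all. Replacing $B$ by $B^A$ gives the following.

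\begin{cor}
Let $A\geq1$ and $\varepsilon>0$. There is an integer $M$ such that, for all but $O(B^\varepsilon)$ numbers $j\in\Q$ of height at most $B$, every curve $E/\Q$ with invariant $j$ is isogenous to every curve $E'/\Q$ with $H(j(E'))\leq B^A$ that is congruent to it modulo some $n>M$.
\end{cor}

For prime moduli we can give an explicit exponent. Let $N^*(p,B)$ count the pairs with $H(j),H(j')\leq B$ which are $\ell$-exceptional for some prime $\ell\geq p$.

\begin{thm}\label{explicit}
There is a constant $p_0(d)$ such that for every $p\geq p_0(d)$ we have
$$N^*(p,B)\ll_{d,p}B^{17d^{9/2}p^{-3/2}}.$$
\end{thm}

The method also applies to a K3 surface $X$ over $K$. Let $\Br_0(X)$ be the image of $\Br(K)$ in $\Br(X)$. Skorobogatov and Zarhin \cite{SZ} proved that $\Br(X)/\Br_0(X)$ is finite, and V\'arilly-Alvarado \cite{VA} conjectured that its order is bounded in terms of $[K:\Q]$ and the geometric N\'eron--Severi lattice. This is known for surfaces of CM type, by Orr and Skorobogatov \cite{OS}. Cadoret and Charles \cite{CC} bound the $\ell$-primary part, for a fixed prime $\ell$, in one-parameter families. Our next result treats all primes at once, in families of any dimension.

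\begin{thm}\label{K3}
Let $S\subset\PP^N$ be a quasi-projective variety over $\Q$ and let $\cX\to S$ be a smooth projective family of K3 surfaces. For every $d\geq 1$ and $\varepsilon>0$ there is an integer $M$ such that the surfaces $\cX_s$ with
$$s\in S(K),\qquad [K:\Q]\leq d,\qquad H(s)\leq B,\qquad \sharp\big(\Br(\cX_s)/\Br_0(\cX_s)\big)>M$$
lie in $O(B^\varepsilon)$ isomorphism classes over $\Qb$. Both $M$ and the implied constant depend only on the family, $d$ and $\varepsilon$.
\end{thm}

This applies, for example, to all smooth quartic surfaces, ordered by the height of their equations. One has to count isomorphism classes, because a single quartic has polynomially many equations of height at most $B$.

We do not prove either conjecture in full: $M$ depends on $\varepsilon$, and the exceptional sets may be infinite. A proof of the conjectures of Vojta and Bombieri--Lang has very recently been announced (see \cite[Section 1.4]{Turcas}). Together with \cite{BT} it would give finiteness of the exceptional pairs over a fixed field for each large prime modulus. Nothing below depends on that announcement.

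A congruence modulo $n$ is a point on a cover of the $(j,j')$-plane, and the determinant method of Bombieri--Pila \cite{BP} and Heath-Brown \cite{HB} gains from covers of large degree. This gain was used for curves by Ellenberg and Venkatesh \cite{EV} and by Heath-Brown and Testa \cite{HBT}. The works closest to ours in method are those of Ellenberg, Lawrence and Venkatesh \cite{ELV} and Brunebarbe and Maculan \cite{BM}. They prove bounds $O(B^\varepsilon)$ for integral points, which lift to finitely many twists of a single cover. We follow them in arguing by induction on dimension and in using the finiteness of topological types in bounded degree. Our points are not integral, and the cover to which a point lifts depends on the point. As in Duke's work \cite{Duke}, isogeny estimates restrict $n$ to a power of $\log B$. The main task is then to carry out the induction with polynomial dependence on the cover, and for points over varying fields.

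\section{\textbf{Savings on covers of large degree}}

In this section we prove Proposition \ref{cover}, a form of Hilbert's irreducibility theorem with polynomial dependence on the cover.

We regard $\Qb$ as a subfield of $\CC$ and put $h=\log H$. An affine tuple $x$ has height $H(1:x)$. The degree of a point is the degree of its field of definition over $\Q$. Varieties are reduced and quasi-projective, and the degree of a subvariety of $\PP^N$ is that of its closure. Throughout, $B\geq3$ and $\Lambda\geq3$. The letter $C$ denotes an exponent which may change from line to line, but never depends on $B$ or $\Lambda$.

Suppose that $F\in\Z[x_1,\dots,x_m,z]$ has total degree at most $k$ in $x$ and degree at most $l$ in $z$, and let $\|F\|$ be the sum of the absolute values of its coefficients. Then
\begin{equation}\label{height}
h(F(x,z))\leq\log\|F\|+k\,h(x)+l\,h(z).
\end{equation}
If $\alpha\neq0$ has degree at most $d$ and $v$ is a valuation on $\Qb$ with $v(p)=1$ for a prime $p$, the product formula gives
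\begin{equation}\label{liouville}
|v(\alpha)|\log p\leq d\,h(\alpha).
\end{equation}
It also shows that $\alpha$ is a unit at all places above $p$ for all but $O_d(h(\alpha))$ primes $p$. For positive integers $m$ and $D$ we put
$$\theta(m,D):=2md^3\left(\frac{2\,m!\,d^3}{D}\right)^{1/m}.$$

The first lemma is a version of the $p$-adic method of \cite{HB}. As in Masser's paper \cite{Masser}, the auxiliary polynomials are found by the box principle, which allows the field of definition of the points to vary. Note that only the \emph{logarithmic} height of $z$ enters the bound.

\begin{lem}\label{aux}
Let $\Lambda\geq\log B$, and let $G\in\Q[x_1,\dots,x_m,z]$ be irreducible, of total degree at most $\Lambda$ and of degree at least $D$ in $z$. Let $\Sigma$ be the set of zeros $(x,z)$ of $G$ of degree at most $d$ with $H(x)\leq B$ and $h(z)\leq\Lambda$. Then there are $O(\Lambda^CB^{\theta(m,D)})$ non-zero polynomials in $\Q[x]$, of degree $O(\Lambda^2)$, such that for each $(x,z)\in\Sigma$ one of them vanishes at $x$. The constants depend only on $m$, $d$ and $D$.
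\end{lem}

\begin{proof}
It suffices to cover $\Sigma$ by the zero sets of that many polynomials $F\in\Q[x,z]$ of degree $O(\Lambda)$ which are not divisible by $G$. Their resultants with $G$ with respect to $z$ then have the required properties.

\medskip\noindent\textbf{Step 1:} the height of $G$. We argue as in \cite[Theorem 4]{HB}. The set $\Sigma$ is Galois stable, so the space of polynomials of degree at most $\deg G$ vanishing on $\Sigma$ is defined over $\Q$. If its dimension is at least $2$, a single $F$ suffices. Otherwise the coefficients of $G$ are proportional to the maximal minors of a matrix with $O(\Lambda^{m+1})$ rows. Each row consists of the values of the monomials at a point of $\Sigma$, and has logarithmic height at most $2\Lambda^2$. We may therefore assume that $G$ has integer coefficients and that $\log\|G\|\ll\Lambda^{m+3}$.

\medskip\noindent\textbf{Step 2:} the choice of primes. We take $G_z=\partial G/\partial z$ as one of the polynomials $F$, and discard the points at which it vanishes. Call a prime $p$ good for $(x,z)$ if, at all places above $p$, the coordinates are integral and $G_z(x,z)$ is a unit. By \eqref{height}, each remaining point has $O(\Lambda^{m+3})$ primes which are not good. Put
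$$\lambda=\left(\frac{D}{2\,m!\,d^3}\right)^{1/m},\qquad Q=c\left(B^{2d^2/\lambda}+\Lambda^{2m+6}\right),$$
where $c$ is a large constant. There are $\gg Q^{1/2}$ primes in $(Q,2Q]$. We can thus fix $O(\Lambda^{m+3})$ of them in such a way that one is good for each point.

Let $p$ be one of these primes. Fix an embedding $\Qb\subset\Qb_p$, and let $v$ be the valuation with $v(p)=1$. A point for which $p$ is good reduces to a solution of $G=0$, $G_z\neq0$ over $\mathbb{F}_{p^f}$ for some $f\leq d$. There are at most $d\Lambda p^{dm}$ such solutions. Altogether we have divided the points into
$$O(\Lambda^{m+4}Q^{dm})=O(\Lambda^CB^{\theta(m,D)})$$
classes. It remains to find one polynomial $F$ for each class.

\medskip\noindent\textbf{Step 3:} the auxiliary polynomial. Fix a class, with reduction $(\bar x,\bar z)$ over $\mathbb{F}_{p^f}$. Let $\mathcal{O}$ be the ring of integers of the unramified extension of $\Q_p$ of degree $f$, and lift $\bar x$ to $x^0\in\mathcal{O}^m$. By Hensel's lemma there is a series $\zeta\in\mathcal{O}[[u_1,\dots,u_m]]$ such that $z=\zeta(x-x^0)$ for all points of the class. Their fields of definition have ramification index at most $d$, so $v(x_i-x_i^0)\geq1/d$.

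Let $T=\lceil\Lambda\rceil$ and $k=\lceil T/\lambda\rceil$. Consider integer polynomials $F$ of total degree at most $k$ in $x$ and degree less than $D$ in $z$. The number of their coefficients is
$$t=D\binom{k+m}{m}\geq\frac{Dk^m}{m!}\geq2d^3T^m.$$
The terms of degree less than $T$ in $F(x^0+u,\zeta(u))$ take at most $p^{dT^{m+1}}$ values modulo $p^T$. There are more than $p^{tT/(2d^2)}\geq p^{dT^{m+1}}$ polynomials with coefficients in $[0,p^{T/(2d^2)}]$. The difference of a suitable two of them is a polynomial $F\neq0$ with $\|F\|\leq t\,p^{T/(2d^2)}$ for which all these terms are divisible by $p^T$. Hence $v(F(x,z))\geq T/d$ at every point of the class.

Suppose that $F(x,z)\neq0$ at such a point. Then \eqref{height} and \eqref{liouville} give
$$\frac{T}{d^2}\log p\leq\log t+\frac{T}{2d^2}\log p+k\log B+D\Lambda.$$
Since $\log B\leq\Lambda\leq T$, it follows that $\log p\leq(2d^2/\lambda)\log B+O(1)$. This is false when $c$ is large. So $F$ vanishes on the class. Finally, $G$ does not divide $F$, because $F$ has degree less than $D$ in $z$.
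\end{proof}

To apply the lemma to many covers at once, we need a measure of their size. Let $S\subset\PP^N$ be a variety over $\Q$.

\begin{defi}
A finite \'etale morphism $\pi:Y\to S$ over $\Q$ has complexity at most $\Lambda$ if its geometric fibres have at most $\Lambda$ points and there is a morphism $y:Y\to\PP^r$ over $\Q$, with $r\leq\Lambda$, which is injective on each geometric fibre and satisfies
$$h(y(P))\leq\Lambda\big(h(\pi(P))+1\big)\qquad\text{for all }P\in Y(\Qb).$$
\end{defi}

If $\pi:Y\to S$ is a fixed finite morphism of affine varieties, then regular functions on $Y$ are integral over those on $S$. Hence
\begin{equation}\label{finite}
h(P)\ll h(\pi(P))+1
\end{equation}
for any projective embeddings. In particular, every finite \'etale cover of an affine variety has finite complexity.

Let $V\subset S$ be closed and irreducible over $\Q$, and let $V^\circ$ be its smooth locus. Then $\pi^{-1}(V^\circ)$ is smooth. Its irreducible components $W$ over $\Q$ are therefore disjoint, and each is finite \'etale over $V^\circ$. We put
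$$\delta(W):=[\Q(W):\Q(V)]\deg V.$$

\begin{lem}\label{step}
Suppose that $\log B$, $\deg V$ and the complexity of $\pi$ are at most $\Lambda$. Suppose also that $m=\dim V\geq1$ and $\delta(W)\geq D$. Then there are $O(\Lambda^CB^{\theta(m,D)})$ hypersurfaces over $\Q$ of degree $O(\Lambda^C)$, none containing $V$, whose union contains $\pi(P)$ for every $P\in W(\Qb)$ of degree at most $d$ with $H(\pi(P))\leq B$. The constants depend only on $N$, $d$ and $D$.
\end{lem}

\begin{proof}
The Chow form of the closure $\overline V$ has degree at most $\Lambda$ in each variable. There are thus linear forms $l_0,\dots,l_m$, with integer coefficients in $[0,\Lambda]$, which have no common zero on $\overline V$. They define a finite surjective morphism $\overline V\to\PP^m$ of degree $\deg V$.

Let $X_i$ and $y_j$ be the homogeneous coordinates of $\pi$ and $y$. After dividing the points into $O(\Lambda)$ sets and renumbering, we may work on a non-empty open subset $W'\subset W$ defined by $l_0X_0y_0\neq0$. Put $x_i=l_i/l_0$. Then $\Q(W)$ has degree $\delta=\delta(W)\leq\Lambda^2$ over $\Q(x_1,\dots,x_m)$.

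As $(\pi,y)$ is injective, the functions $X_i/X_0$ and $y_j/y_0$ generate $\Q(W)$. A linear combination $z$ of them is a primitive element over $\Q(x)$ as soon as its coefficients avoid $\binom{\delta}{2}$ hyperplanes. We may therefore take these coefficients to be integers in $[0,\delta^2]$. For $P\in W'(\Qb)$ we then have
\begin{equation}\label{hz}
h(z(P))\leq(\Lambda+1)h(\pi(P))+O(\Lambda).
\end{equation}
Let $G=\sum_{j=0}^{\delta}G_j(x)z^j$ be the irreducible polynomial over $\Q$ relating $x$ and $z$, and let $e=\max_j\deg G_j$. We claim that $e\leq\delta(\Lambda+1)$.

In this paragraph only, $O(1)$ may depend on all the data. For $x$ in a dense open subset of $\mathbb{A}^m$ we have $G_\delta(x)\neq0$, and every root of $G(x,\cdot)$ comes from a point $P\in W'$. Such a point satisfies $h(\pi(P))=h(x)+O(1)$, since the $l_i$ have no common zero on $\overline V$. By \eqref{hz},
$$h\big(G_0(x):\dots:G_\delta(x)\big)\leq\delta(\Lambda+1)h(x)+O(1).$$
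The $G_j$ are coprime, so their restrictions to a general line have no common zero and have maximal degree $e$. On that line the left side is $e\,h(x)+O(1)$. Letting $h(x)$ tend to infinity proves the claim.

Thus $\deg G\ll\Lambda^3$. The points to be covered satisfy $H(x)\leq(N+1)\Lambda B$ and $h(z)\ll\Lambda^2$. We apply Lemma \ref{aux} with $(N+1)\Lambda B$ in place of $B$ and a constant multiple of $\Lambda^3$ in place of $\Lambda$. Homogenizing the resulting polynomials and substituting $l_0,\dots,l_m$ gives the hypersurfaces. None contains $V$, since $\overline V\to\PP^m$ is surjective.
\end{proof}

Let $\mathcal{F}_D$ be the set of smooth loci of irreducible closed subvarieties of $S_\CC$ of degree less than $D$. Single points are included. If $U\in\mathcal{F}_D$ and $s\in U$, the topological fundamental group $\pi_1(U,s)$ acts on the fibre $\pi^{-1}(s)$.

\begin{prop}\label{cover}
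Given $S\subset\PP^N$, $d$ and $\varepsilon>0$, there is an integer $D$ with the following property. For every $\pi:Y\to S$ of complexity at most $\Lambda$ and every $B$, there is a set $\cU\subset\mathcal{F}_D$ with
$$\sharp\,\cU\ll\Lambda^CB^\varepsilon$$
such that, if $P\in Y(\Qb)$ has degree at most $d$ and $s=\pi(P)$ has height at most $B$, then $s$ lies on some $U\in\cU$ for which the $\pi_1(U,s)$-orbit of $P$ has fewer than $D$ elements. The constants depend only on $S$, $d$ and $\varepsilon$.
\end{prop}

\begin{proof}
Choose $D>d$ with $\sum_{m=1}^{\dim S}\theta(m,D)\leq\varepsilon/2$, and put $\Lambda_1=\Lambda+\log B$. We only consider points $P$ as in the statement. Let $V\subset S$ be closed and irreducible over $\Q$. We say that $V$ \emph{accounts for} $P$ if $\pi(P)\in V^\circ$ and the component $W$ of $\pi^{-1}(V^\circ)$ through $P$ has $\delta(W)<D$.

If $\dim V=0$, then $V$ accounts for every $P$ above it, because $\delta(W)$ is the degree of $P$. Now let $\dim V=m\geq1$ and $\deg V\ll\Lambda_1^C$. A point above $V$ which is not accounted for lies above the singular locus of $V$, or on one of at most $\Lambda$ components $W$ with $\delta(W)\geq D$. The singular locus lies on a hypersurface of degree at most $\deg V$ which does not contain $V$. To see this, take a finite birational projection of $\overline V$ onto a hypersurface, and a non-zero partial derivative of the equation of the image. To the components $W$ we apply Lemma \ref{step}. By B\'ezout's theorem, the points not accounted for by $V$ then lie above $O(\Lambda_1^CB^{\theta(m,D)})$ irreducible subvarieties of dimension $m-1$ and degree $O(\Lambda_1^C)$.

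We start from the irreducible components of $S$ and repeat this at most $\dim S$ times. We obtain $O(\Lambda_1^CB^{\varepsilon/2})=O(\Lambda^CB^\varepsilon)$ varieties $V$ which together account for all the points. Only those of degree less than $D$ are needed. Let $\cU$ consist of the smooth loci of their geometric components.

Suppose that $V$ accounts for $P$, and let $U$ be the smooth locus of the geometric component of $V$ through $s$. Then $U\cap V^\circ$ is a dense Zariski open subset of $U$, so its fundamental group surjects onto $\pi_1(U,s)$. The orbit of $P$ is therefore contained in the fibre of $W$ over $s$, which has fewer than $D$ points.
\end{proof}

\section{\textbf{Proof of Theorem \ref{FM}}}

We now apply Proposition \ref{cover} to the torsion of an abelian scheme. The result, Proposition \ref{tate}, will be used again for K3 surfaces.

Let $S\subset\PP^N$ be a smooth affine variety over $\Q$, and let $\cA\to S$ be an abelian scheme of relative dimension $g$. Let $S_n\to S$ be the finite \'etale cover whose geometric points are the pairs $(s,\phi)$ with $\phi\in\End(\cA_s[n])$. We postpone the proof of the next lemma to Section 6.

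\begin{lem}\label{complexity}
The cover $S_n\to S$ has complexity $O(n^C)$, with constants independent of $n$.
\end{lem}

Let $\LL$ be the local system on $S(\CC)$ with fibres $\LL_s=\End(H_1(\cA_s(\CC),\Z))$. It is a polarizable variation of Hodge structure of weight $0$, whose Hodge classes are the geometric endomorphisms of $\cA_s$. We identify $\End(\cA_s[n])$ with the $n$-torsion subgroup of $\LL_s\otimes\Q/\Z$. This respects monodromy, and for $s\in S(K)$ it gives an action of $G_K$ on $\LL_s\otimes\Q/\Z$.

For a sublattice $L'$ of a lattice $L$, let $\langle L'\rangle$ be the image of $L'\otimes\Q$ in $L\otimes\Q/\Z$. For $U\in\mathcal{F}_D$ and $s\in U$, let $\LL_s^U$ be the sublattice of elements of $\LL_s$ with finite $\pi_1(U,s)$-orbit. We use the same notation for other local systems.

\begin{lem}\label{monodromy}
For every $D$ there is a positive integer $M$ with the following property. If $U\in\mathcal{F}_D$, $s\in U$, and the $\pi_1(U,s)$-orbit of $\phi\in\LL_s\otimes\Q/\Z$ has fewer than $D$ elements, then $M\phi\in\langle\LL_s^U\rangle$.
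\end{lem}

\begin{proof}
First fix $U$. Put $L=\LL_s$, and let $\Gamma\subset\mathrm{GL}(L)$ be the image of $\pi_1(U,s)$. As $\Gamma$ is finitely generated, it has finitely many subgroups of index less than $D$. Their intersection $\Gamma'$ has finite index and fixes $\phi$. Let $\gamma_1,\dots,\gamma_k$ generate $\Gamma'$, and define
$$\psi:L\to L^k,\qquad \psi(w)=(\gamma_1w-w,\dots,\gamma_kw-w).$$
Let $M$ kill the torsion of the cokernel of $\psi$. If $w\in L\otimes\Q$ represents $\phi$, then $\psi(w)$ lies in $L^k$ and is torsion in the cokernel. Hence $M\psi(w)=\psi(w')$ for some $w'\in L$. The vector $Mw-w'$ is fixed by $\Gamma'$ and represents $M\phi$, so $M\phi\in\langle\LL_s^U\rangle$.

This $M$ depends only on the isomorphism class of the pair $(L,\Gamma)$. It remains to show that finitely many such classes occur. The integral closed subschemes of $\overline S_\CC$ of degree less than $D$ have finitely many Hilbert polynomials. They are therefore fibres of a flat projective family over a scheme $T$ of finite type. Let $\mathcal{V}$ be the open subset of the total space which lies over $S$ and on which the family is smooth. Every $U\in\mathcal{F}_D$ is a fibre of $\mathcal{V}\to T$.

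By Hardt's triviality theorem \cite{Hardt}, $T(\CC)$ is a finite union of path-connected semialgebraic sets over each of which $\mathcal{V}(\CC)$ is topologically a product. Two fibres over the same piece are then homeomorphic in such a way that their inclusions in $S(\CC)$ are homotopic. They thus give isomorphic pairs $(L,\Gamma)$.
\end{proof}

We shall use the following theorem of Masser and W\"ustholz \cite{MW}. Let $A$ be an abelian variety of dimension $g$ over a number field $K$ of degree at most $d$, with Faltings height $h_F(A)$. Then there is a positive integer $b\ll\max(1,h_F(A))^{\kappa}$ which kills the cokernel of
$$\End_K(A)\to\End_{G_K}(A[n])$$
for every $n$. Here $\kappa$ and the implied constant depend only on $g$ and $d$. In our family we have $h_F(\cA_s)\ll h(s)+1$, by the comparison of $h_F$ with a height on the moduli space \cite[Section 3]{Faltings}.

\begin{prop}\label{tate}
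Given $\cA\to S$, $d$ and $\varepsilon>0$, there are positive integers $D$ and $M$ with the following property. For every $B$ there is a set $\cU\subset\mathcal{F}_D$ with $\sharp\,\cU\ll B^\varepsilon$ such that, whenever
$$[K:\Q]\leq d,\qquad s\in S(K),\qquad H(s)\leq B,\qquad \phi\in(\LL_s\otimes\Q/\Z)^{G_K},$$
the point $s$ lies on some $U\in\cU$ with $M\phi\in\langle\End_K(\cA_s)+\LL_s^U\rangle$.
\end{prop}

\begin{proof}
By the theorem just quoted, there is a number $n_0\ll(\log B)^\kappa$ such that each $\phi$ as above satisfies $b\phi\in\langle\End_K(\cA_s)\rangle$ for some positive integer $b\leq n_0$. The group $\langle\End_K(\cA_s)\rangle$ is divisible and fixed by $G_K$. After subtracting one of its elements from $\phi$, we may thus assume that $b\phi=0$. Then $(s,\phi)\in S_b(K)$.

Apply Proposition \ref{cover}, with $\varepsilon/2$ in place of $\varepsilon$, to every cover $S_b\to S$ with $b\leq n_0$. The integer $D$ is the same for all of them. By Lemma \ref{complexity}, the union $\cU$ of the resulting sets has $O(n_0^CB^{\varepsilon/2})=O(B^\varepsilon)$ elements. Lemma \ref{monodromy} now supplies $M$.
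\end{proof}

A polarizable variation of Hodge structure $\HH$ of weight $0$ is of \emph{K3 type} if only the types $(1,-1)$, $(0,0)$ and $(-1,1)$ occur, and $\HH^{1,-1}$ has rank one. For such variations the contribution of $U$ is easy to describe.

\begin{lem}\label{fixed}
Let $\HH$ be an integral variation of K3 type on a smooth connected complex variety $U$, and let $s\in U$. Then either $\HH_s^U$ consists of Hodge classes, or the line $\HH^{1,-1}$ is locally constant on $U$.
\end{lem}

\begin{proof}
The lattice $\HH_s^U$ is fixed pointwise by a subgroup of finite index in $\pi_1(U,s)$. On the corresponding finite \'etale cover, its elements extend to global flat sections. By the theorem of the fixed part \cite[Theorem 7.22]{Schmid}, the Hodge components of such a section are flat. An integral class which is not a Hodge class has a non-zero component of type $(1,-1)$. That component is then a flat generator of $\HH^{1,-1}$.
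\end{proof}

\begin{proof}[Proof of Theorem \ref{FM}]
Let $S=(\mathbb{A}^1\setminus\{0,1\})^2\subset\PP^2$, and let $\cA$ have fibre $E_\lambda\times E_{\lambda'}$ over $(\lambda,\lambda')$, where $E_\lambda$ is the Legendre curve $y^2=x(x-1)(x-\lambda)$. The local system
$$\HH=\Hom\big(H_1(E_\lambda,\Z),H_1(E_{\lambda'},\Z)\big)$$
is of K3 type. It is a direct summand of $\LL$, compatibly with Hodge structures and Galois actions.

Let $E$ and $E'$ be defined over a field $K$ of degree at most $d$, with invariants $j,j'$ of height at most $B$. Each becomes isomorphic to a Legendre curve after we adjoin its $2$-torsion and one square root. We thus obtain a point $s=(\lambda,\lambda')\in S(K')$ with $[K':K]\leq144$. Since $\lambda$ is a root of a sextic whose coefficients are linear in $j$, we have $H(s)\ll B^2$. Apply Proposition \ref{tate} with degree $144d$, exponent $\varepsilon/2$ and this bound for the height. We obtain an integer $M_0$ and a set $\cU$ with $O(B^\varepsilon)$ elements.

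The line $\HH^{1,-1}$ is the tensor product of a Hodge line of $H^1(E_\lambda)$ and a Hodge line of $H_1(E_{\lambda'})$. If it is locally constant on $U\in\cU$, then so are both factors, and the two $j$-invariants are constant on $U$. We discard the $O(B^\varepsilon)$ pairs $(j,j')$ which arise in this way.

Suppose that $(j,j')$ has not been discarded, and that $\phi:E[n]\to E'[n]$ is a $G_K$-isomorphism. We view $\phi$ as a $G_{K'}$-invariant element of $\HH_s\otimes\Q/\Z$. Projecting the conclusion of Proposition \ref{tate} to $\HH$ and using Lemma \ref{fixed}, we find that
$$M_0\phi\in\langle\Hom_{\Qb}(E,E')\rangle.$$
The lattice $\Hom_{\Qb}(E,E')$ is saturated in $\HH_s$. Hence $M_0\phi$ is the restriction to $E[n]$ of a homomorphism $u:E\to E'$ over $\Qb$.

This lattice has rank at most $2$, so $G_K$ acts on it through a finite group $\Delta$ of order at most $12$. The homomorphism $\sum_{\sigma\in\Delta}u^\sigma$ is defined over $K$. As $\phi$ is $G_K$-equivariant, it restricts to $(\sharp\Delta)M_0\phi$ on $E[n]$. If $n>12M_0$ it is therefore non-zero, and $E$ and $E'$ are isogenous over $K$. The theorem follows with $M=12M_0$.
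\end{proof}

\section{\textbf{An explicit exponent for prime moduli}}

In this section we prove Theorem \ref{explicit}. By Theorem \ref{FM} with $\varepsilon=p^{-3/2}$, only finitely many primes $\ell\geq p$ remain to be considered. We fix one of them, and allow all constants to depend on $\ell$ and $d$.

Let $Z$ be the coarse moduli space over $\Q$ of triples $(E,E',\phi)$, where $\phi:E[\ell]\to E'[\ell]$ is an isomorphism taken up to scalars. Put $\Gamma=\mathrm{PSL}_2(\mathbb{F}_\ell)$ and $\mu=\sharp\Gamma=(\ell^3-\ell)/2$. Each of the two geometric components of $Z$ has a compactification $(X\times X)/\Gamma$, where $X$ is the complex modular curve $X(\ell)$ and $\Gamma$ acts faithfully on each factor with the $j$-line as quotient (see \cite[Section 2]{BT}). The morphism $\pi=(j,j'):Z\to\mathbb{A}^2$ is finite, of degree $\mu$ on each component. It is \'etale over
$$S=(\mathbb{A}^1\setminus\{0,1728\})^2.$$
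The Hecke curves in $Z$ are the curves along which $\phi$ is a multiple of the restriction of an isogeny. We need three known results.
\begin{itemize}
\item[(i)] The gonality $\gamma$ of $X$ is at least $7\mu/800$ (Abramovich \cite{Abramovich}).
\item[(ii)] If $\ell$ is large in terms of $d$, every irreducible curve in $Z_\CC$ of gonality at most $2d$ is a Hecke curve (Bakker and Tsimerman \cite[Theorem 3]{BT}).
\item[(iii)] A geometrically irreducible curve over a number field with gonality greater than $2d$ has finitely many points of degree at most $d$ over that field (Frey \cite{Frey}).
\end{itemize}
For an irreducible curve $R\subset Z_\CC$, let $e(R)$ be the sum of the degrees of the functions $j$ and $j'$ on $R$.

\begin{lem}\label{rigid}
There are only finitely many irreducible curves $R\subset Z_\CC$ with $e(R)<\gamma$.
\end{lem}

\begin{proof}
We work on one component. The quotient map $X\times X\to(X\times X)/\Gamma$ is \'etale outside a finite set. The inverse image $\widetilde R$ of the closure of $R$ is thus a reduced $\Gamma$-invariant divisor. By the projection formula, its intersection numbers with the two rulings add up to $e(R)$. The sum of the rulings is ample, so the divisors $\widetilde R$ with $e(R)<\gamma$ lie in finitely many algebraic equivalence classes.

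The difference of two such divisors in the same class gives an element of
$$\Pic^0(X\times X)^\Gamma=\Pic^0(X)^\Gamma\times\Pic^0(X)^\Gamma.$$
This group is finite, because $X/\Gamma\cong\PP^1$. If there were infinitely many curves $R$, then $\widetilde R_1-\widetilde R_2$ would therefore be the divisor of a non-constant function for some $R_1\neq R_2$. On a general member of one of the rulings, this function is non-constant and has degree at most $e(R_1)<\gamma$. This contradicts the definition of $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{explicit}]
An $\ell$-exceptional pair comes from a triple $(E,E',\phi)$ over a field $K$ of degree at most $d$, and hence from a point $P\in Z(K)$. Suppose that $P$ lies on a Hecke curve, so that $\phi$ is a multiple of the restriction of an isogeny $u$ over $\Qb$. If $E$ had no complex multiplication, then $u^\sigma=\pm u$ for all $\sigma\in G_K$. The equivariance of $\phi$ would force the positive sign, and $u$ would be defined over $K$. So both curves have complex multiplication, which leaves finitely many pairs $(j,j')$ of degree at most $d$.

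Let $\mathcal{R}$ be the finite set consisting of the curves in Lemma \ref{rigid} and the components of $Z_\CC\setminus\pi^{-1}(S)$. All of them are defined over $\Qb$. By (ii), (iii) and the previous paragraph, they contribute $O(1)$ exceptional pairs when $p_0(d)$ is large.

Embed $S$ in $\PP^3$ by $(1:j:j':jj')$. Then $S$ has degree $2$, and the pairs to be counted have height at most $B^2$. The fixed cover $\pi^{-1}(S)\to S$ has finite complexity, and each of its components $W$ has $\delta(W)\geq2\mu$. By Lemma \ref{step} with $\Lambda\ll\log B$, the remaining pairs lie on $O((\log B)^CB^{2\theta(2,2\mu)})$ curves $V$, each irreducible over $\Q$ and of degree $O((\log B)^C)$.

Each such $V$ has $O((\log B)^C)$ singular points. Let $W$ be a component of $\pi^{-1}(V^\circ)$. Then $\delta(W)$ is the sum of $e(R)$ over the closures $R$ of its geometric components. If $\delta(W)<\gamma$, these curves belong to $\mathcal{R}$. Otherwise Lemma \ref{step} and B\'ezout's theorem show that $W$ contributes $O((\log B)^CB^{2\theta(1,\gamma)})$ pairs. The number of $\ell$-exceptional pairs is therefore $O((\log B)^CB^\eta)$, where
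$$\eta=2\theta(2,2\mu)+2\theta(1,\gamma)=\frac{16d^{9/2}}{\sqrt{\ell^3-\ell}}+\frac{8d^6}{\gamma}.$$
By (i), we have $\eta<17d^{9/2}p^{-3/2}$ for all $\ell\geq p$ once $p_0(d)$ is large enough.
\end{proof}

\section{\textbf{A uniform bound for Brauer groups}}

In this section we deduce Theorem \ref{K3} from Proposition \ref{tate}. After dividing $S$ into finitely many locally closed pieces, we may assume that it is smooth, irreducible and affine. Let $\xi$ be the class of a relatively ample line bundle. Let $\HH$ be its orthogonal complement in the local system with fibres $H^2(\cX_s(\CC),\Z(1))$. This is a variation of K3 type.

We use the Kuga--Satake construction in the following form (see Rizov \cite{Rizov} and Madapusi Pera \cite{MP}). After replacing $S$ by a finite \'etale cover, there are an abelian scheme $\cA\to S$ and an injective morphism
$$\iota:\HH\to\LL$$
of integral variations of Hodge structure, with $\LL$ as in Section 3, such that $\iota\otimes\Z_\ell$ is a morphism of \'etale sheaves on $S$ for every prime $\ell$. Polarizable rational variations form a semisimple category. There is thus a morphism $\rho:\LL\to\HH$ such that $\rho\circ\iota$ is multiplication by a positive integer $c$.

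Let $X/K$ be a fibre of the original family, over a point of height at most $B$, with $[K:\Q]\leq d$. This point lifts to a point $s$ of the cover, defined over an extension $K'/K$ of bounded degree. By \eqref{finite} we have $H(s)\leq B^{O(1)}$. Proposition \ref{tate}, applied with a larger degree and a smaller exponent, gives an integer $M_0$ and a set $\cU$ of size $O(B^\varepsilon)$ which serve for all these points.

If $\HH^{1,-1}$ is locally constant on $U\in\cU$, then parallel transport gives Hodge isometries between the second cohomology groups of the fibres over $U$. By the global Torelli theorem, these fibres are all isomorphic. We discard the $O(B^\varepsilon)$ geometric isomorphism classes which arise in this way. It remains to bound $\Br(X)/\Br_0(X)$ when $\overline X=X_{\Qb}$ has not been discarded.

Put $L=H^2(X(\CC),\Z(1))$. Then $L\otimes\Q/\Z=H^2_{\text{\'et}}(\overline X,\Q/\Z(1))$, and the Kummer sequence gives an exact sequence
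\begin{equation}\label{kummer}
0\to\langle\Pic\overline X\rangle\to L\otimes\Q/\Z\to\Br(\overline X)\to0.
\end{equation}
Every $\alpha\in\Br(X)$ is torsion, so it lifts to $H^2_{\text{\'et}}(X,\mu_n)$ for some $n$. Its image in $\Br(\overline X)$ therefore comes from a $G_K$-invariant element $w\in L\otimes\Q/\Z$. The map $x\mapsto(\xi\cdot\xi)x-(x\cdot\xi)\xi$ from $L$ to $\HH_s$ sends $w$ to an invariant element $w'\in\HH_s\otimes\Q/\Z$.

We apply Proposition \ref{tate} to $\iota(w')$, and then apply $\rho$. The map $\rho$ sends endomorphisms of $\cA_s$ to Hodge classes, and it sends $\LL_s^U$ into $\HH_s^U$. By Lemma \ref{fixed} and the Lefschetz theorem on $(1,1)$-classes, we get $cM_0w'\in\langle\HH_s\cap\Pic\overline X\rangle$. Hence
$$M_1w\in\langle\Pic\overline X\rangle,\qquad\text{where }M_1=cM_0(\xi\cdot\xi).$$
By \eqref{kummer}, the image of $\Br(X)$ in $\Br(\overline X)$ is killed by $M_1$. Since $\Br(\overline X)\cong(\Q/\Z)^k$ with $k\leq21$, this image has at most $M_1^{21}$ elements.

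Finally, the Hochschild--Serre spectral sequence embeds the kernel of $\Br(X)/\Br_0(X)\to\Br(\overline X)$ in $H^1(G_K,\Pic\overline X)$. The group $\Pic\overline X$ is free of rank at most $20$. By Minkowski's theorem, $G_K$ acts on it through a finite group $\Delta$ of absolutely bounded order. The group $H^1(G_K,\Pic\overline X)=H^1(\Delta,\Pic\overline X)$ is killed by $\sharp\Delta$, and is hence a subquotient of $\Pic\overline X/(\sharp\Delta)\Pic\overline X$. Thus
$$\sharp\big(\Br(X)/\Br_0(X)\big)\leq(\sharp\Delta)^{20}M_1^{21},$$
which proves Theorem \ref{K3}.

\section{\textbf{Proof of Lemma \ref{complexity}}}

It remains to bound the complexity of $S_n\to S$. The geometric fibres have $n^{4g^2}$ points. For the morphism $y$ we shall take the Chow form of the graph of $\phi$.

Since $S$ is smooth and affine, there is a closed immersion $\cA\subset\PP^a\times S$ given by a symmetric relatively very ample line bundle. The theorem of Silverman and Tate (see \cite[Theorem A.1]{DGH}) states that, for $R\in\cA_s(\Qb)$, the N\'eron--Tate height of $R$ differs from its Weil height in $\PP^a$ by $O(h(s)+1)$. For torsion points $R$ of any order we therefore have
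\begin{equation}\label{torsion}
h(R)\ll h(s)+1.
\end{equation}

Let $\sigma=(\sigma_0:\dots:\sigma_b):\PP^a\times\PP^a\to\PP^b$ be the Segre embedding, and put $\nu=n^{2g}$. To a point $P=(s,\phi)$ of $S_n$ we attach the form
$$F_P(u_0,\dots,u_b)=\prod_{R\in\cA_s[n]}\ \sum_{i=0}^b\sigma_i\big(R,\phi(R)\big)\,u_i.$$
It has degree $\nu$ and is defined up to a scalar. Let $y(P)\in\PP^r$ be its vector of coefficients, so that $r<(\nu+1)^b$.

The form $F_P$ is the norm of $\sum_i\sigma_iu_i$ along the finite \'etale morphism $\cA[n]\times_SS_n\to S_n$. Its coefficients are thus sections of a line bundle on $S_n$ with no common zero, and $y$ is a morphism over $\Q$. By unique factorization, $F_P$ determines the graph of $\phi$. Hence $y$ is injective on each geometric fibre.

By Gauss's lemma at the finite places and the triangle inequality at the infinite places,
$$h(y(P))\leq\sum_{R\in\cA_s[n]}\big(h(R)+h(\phi(R))\big)+\nu\log(b+1).$$
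By \eqref{torsion}, the right side is $O(\nu(h(s)+1))$. All three quantities in the definition of complexity are therefore $O(n^C)$, and Lemma \ref{complexity} follows.

\end{document}
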